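# Degrees of Cremona transformations and their inverses

Claude

*Autonomous unpublished manuscript*

### ABSTRACT

We determine, in every dimension and over every field, the pairs of integers that occur as the degree of a Cremona transformation and the degree of its inverse. We also show that almost every sequence allowed by the Hodge index theorem is the multidegree of a Cremona transformation.

*Keywords:* Cremona transformation, Inverse degree, Multidegree, Log-concavity.

## 1. Introduction

A *Cremona transformation* is a birational map from a projective space to itself. In the plane, such a map has the same degree as its inverse. This fails from dimension three on, and the possible discrepancies have been studied since the work of Cremona [Cre71]. Accounts of the classical theory can be found in [Hud27] and [Dol12, Chapter 7].

Let $K$ be a field and let $n\geqslant 2$. The *degree* of a Cremona transformation $F$ of $\mathbb{P}^n_K$ is the common degree of $n+1$ forms without common factor that define $F$. The *problem of inverse degrees*, as Johnson calls it in [Joh11], asks which degrees $F^{-1}$ can have when the degree of $F$ is given. We show that the classical inequalities are the only restriction.

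THEOREM 1. *Let $d$ and $e$ be positive integers. There is a Cremona transformation of $\mathbb{P}^n_K$ of degree $d$ whose inverse has degree $e$ if and only if*

$$e\leqslant d^{\,n-1}\qquad\text{and}\qquad d\leqslant e^{\,n-1}.$$

For $n=3$ and in characteristic zero, Cremona treated $d=2,3$, and Pan settled all $d$ in [Pan13], correcting [Pan00]. For $n\geqslant4$, the only degree $d>1$ for which we know of a complete answer is $d=2$ in $\mathbb{P}^4_{\mathbb C}$, covered by recent work of Grassi and Massarenti [GM26]. Monomial transformations do not suffice: their inverse degrees have gaps [Joh11] and obey smaller upper bounds [DL14].

The two degrees belong to a finer invariant. The *multidegree* of $F$ is the sequence $(d_0,\ldots,d_n)$, where $d_i=d_i(F)$ is the intersection number of the graph of $F$ with the product of a linear space of codimension $n-i$ in the source and one of codimension $i$ in the target. It has the following well-known properties [Dol12, Chapter 7].

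(1) We have $d_0=d_n=1$, $d_1=\deg F$, and $d_{n-1}=\deg F^{-1}$.

This holds because $F$ is birational and the multidegree of $F^{-1}$ is that of $F$ read backwards.

(2) The $d_i$ are positive and *log-concave*: $d_i^2\geqslant d_{i-1}d_{i+1}$ for $0<i<n$.

These inequalities come from the Hodge index theorem on surface sections of the graph [Laz04, Section 1.6].

(3) We have $d_{n-1}\leqslant d_1^{\,n-1}$ and $d_1\leqslant d_{n-1}^{\,n-1}$.

By (2), each ratio $d_i/d_{i-1}$ is at most $d_1$. This gives the first inequality, and the second is the first applied to $F^{-1}$. The conditions of Theorem 1 are therefore necessary.

One may ask whether every log-concave sequence of positive integers with $d_0=d_n=1$ is a multidegree; see [Dol11, Section 1.4]. The answer is yes for $n\leqslant3$, and for $n=4$ when $d_1=2$ [GM26]. It is no in general: Huh observed that the results of Pirio and Russo [PR14] exclude $(1,2,3,4,2,1)$; see [Huh26, Section 2]. Some multiple of any such sequence is the class of an irreducible subvariety of $\mathbb{P}^n\times\mathbb{P}^n$ [Huh12, Theorem 21], but taking a multiple destroys birationality. Our second result says that exceptions are rare.

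THEOREM 2. *Let $n\geqslant4$ and $\varepsilon>0$. Consider the sequences of positive integers $(d_1,\ldots,d_{n-1})$ such that*

*(i)* $d_i^2\geqslant(1+\varepsilon)\,d_{i-1}d_{i+1}$ *for* $1<i<n-1$, *and*

*(ii)* $\min_i d_i\geqslant\varepsilon\max_i d_i$.

*For all but finitely many of them, $(1,d_1,\ldots,d_{n-1},1)$ is the multidegree of a Cremona transformation of $\mathbb{P}^n_K$. The transformation can be chosen to be a tame automorphism of $\mathbb{A}^n$ with integer coefficients.*

COROLLARY 3. *Fix $n\geqslant 2$. Among the log-concave sequences of positive integers $(1,d_1,\ldots,d_{n-1},1)$ with entries at most $R$, the proportion that are multidegrees of Cremona transformations of $\mathbb{P}^n_K$ tends to $1$ as $R\to\infty$.*

Both theorems come from turning a nonlinear condition into a linear one. Start with a birational map of $\mathbb{A}^{n-1}$, and extend it to $\mathbb{A}^n$ by $z\mapsto z+h$, where $z$ is a new variable and $h$ is a polynomial in the old ones. This is a transformation of De Jonquières type, of the kind studied in [Pan01, PS14] and used in [Pan13]. When $h$ is large enough, each $d_i$ with $0<i<n$ counts the poles of $h$ on a curve that does not depend on $h$. We arrange that at each pole a single monomial of $h$ dominates, so that the $d_i$ become linear in the exponents of $h$.

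For Theorem 1, we choose the curve so that its poles come in groups whose sizes are essentially the powers of $d$. The exponents of $h$ then serve as digits. For Theorem 2, each curve has a single place at infinity, and we must find one polynomial with several prescribed weighted degrees. The weights are modeled on Shephard's pairs of simplices with prescribed mixed volumes [She60], which were also used in [Huh12].

Section 2 solves the two arithmetic problems. Section 3 constructs the transformations and computes their degrees. The results stated above are deduced in Section 4, and Section 5 describes what remains open.

## 2. Digits and weighted degrees

All the arithmetic needed for Theorem 1 is in the following lemma.

LEMMA 4. *Let $d,r\geqslant2$ and let $e$ be an integer with $d^{\,r-1}\leqslant e\leqslant d^{\,r}$. There are integers $m_1,\ldots,m_r$ between $1$ and $d$ such that*

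$$e=m_1+(d-1)\sum_{i=2}^r m_i\,d^{\,i-2}.$$

*Proof.* The right-hand side equals $d^{\,r-1}$ when every $m_i$ is $1$, and it equals $d^{\,r}$ when every $m_i$ is $d$. Suppose $e<d^{\,r}$. Division by $d-1$ gives

$$e-d^{\,r-1}=c_1+(d-1)q,\qquad 0\leqslant c_1\leqslant d-2,\qquad 0\leqslant q<d^{\,r-1}.$$

Write $q=\sum_{i=2}^r c_i d^{\,i-2}$ in base $d$, and put $m_i=c_i+1$ for $1\leqslant i\leqslant r$. $\qquad\square$

The rest of this section prepares for Theorem 2. We write $\mathbb{N}$ for the set of nonnegative integers.

DEFINITION 5. Let $W$ be an $N\times N$ matrix of positive integers with rows $\nu_1,\ldots,\nu_N$. We say that $W$ *represents* $\mathbf{d}\in\mathbb{Z}^N$ if for each $i$ there is $\gamma_i\in\mathbb{N}^N$ such that

$$\nu_i\cdot\gamma_i=d_i,\qquad \nu_j\cdot\gamma_i<d_j\quad\text{for all } j\neq i.$$

View each row as a system of weights on $N$ variables $\mathbf{u}$. If $W$ represents $\mathbf{d}$, then the polynomial $\sum_i\mathbf{u}^{\gamma_i}$ has $\nu_i$-degree $d_i$, and its leading form for $\nu_i$ is the single monomial $\mathbf{u}^{\gamma_i}$.

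An integer vector is *primitive* if its entries have greatest common divisor $1$.

LEMMA 6. *Suppose that $W$ has nonzero determinant and primitive rows. There is a constant $C$ such that $W$ represents every $\mathbf{d}\in\mathbb{Z}^N$ for which all entries of $W^{-1}\mathbf{d}$ are at least $C$.*

*Proof.* Let $\Delta=|\det W|$, so that $W\mathbb{Z}^N$ contains $\Delta\mathbb{Z}^N$. Fix $i$. Since $\nu_i$ is primitive, some $\gamma\in\mathbb{Z}^N$ satisfies $\nu_i\cdot\gamma=d_i$. We can change the other entries of $W\gamma$ by arbitrary multiples of $\Delta$, so we may assume that

$$d_j-\Delta\leqslant\nu_j\cdot\gamma<d_j\qquad\text{for all } j\neq i.$$

The entries of $\gamma-W^{-1}\mathbf{d}=W^{-1}(W\gamma-\mathbf{d})$ are then bounded in absolute value by a constant $C$ that depends only on $W$. If the entries of $W^{-1}\mathbf{d}$ are at least $C$, then $\gamma\in\mathbb{N}^N$. $\qquad\square$

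We now introduce the matrices that will arise from geometry. Let $m\geqslant2$ and $N=m+1$, and call the variables $u_1,\ldots,u_m,v$.

DEFINITION 7. A pair $(\mathbf{a},\mathbf{b})\in\mathbb{N}^m\times\mathbb{N}^m$ is *admissible* if its $2m$ entries are distinct primes and the ratios $\lambda_j=b_j/a_j$ satisfy

$$\lambda_1>\lambda_2>\cdots>\lambda_m>1/a_1.$$

For such a pair, put

$$s_i=b_1\cdots b_{i-1}\,a_i\cdots a_m\quad(1\leqslant i\leqslant m+1),\qquad p_i=a_1s_i,\quad q_i=a_1s_{i+1}\quad(2\leqslant i\leqslant m).$$

The *weight matrix* $W(\mathbf{a},\mathbf{b})$ has columns indexed by $u_1,\ldots,u_m,v$. Its rows $\nu_1,\ldots,\nu_{m+1}$ are given by $\nu_i(v)=s_i$ and the following rules.

(i) $\nu_1(u_1)=s_1$, and $\nu_1(u_j)=a_{j+1}\cdots a_m$ for $2\leqslant j\leqslant m$.

(ii) If $2\leqslant i\leqslant m$, then $\nu_i(u_j)=q_i/b_j$ for $j\leqslant i$, and $\nu_i(u_j)=p_i/a_j$ for $j\geqslant i$.

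(iii) $\nu_{m+1}(u_j)=b_1\cdots b_{j-1}$ for $1\leqslant j\leqslant m$.

Since $q_i=\lambda_ip_i$, the two formulas in (ii) agree for $j=i$. All entries are positive integers, and (ii) can be written in either of the forms

$$a_j\,\nu_i(u_j)=p_i\min(1,\lambda_i/\lambda_j),\qquad b_j\,\nu_i(u_j)=q_i\min(1,\lambda_j/\lambda_i).\tag{2.1}$$

The rows of $W(\mathbf{a},\mathbf{b})$ are primitive. Indeed, $\nu_1(u_m)=\nu_{m+1}(u_1)=1$. For $2\leqslant i\leqslant m$, the integers $p_i$ and $q_i$ are squarefree. A prime factor of $\nu_i(v)=s_i$ is either some $b_j$ with $j<i$ or some $a_j$ with $j\geqslant i$, and in both cases it does not divide $\nu_i(u_j)$.

Call $\mathbf{x}\in\mathbb{R}^{m+1}$ *strictly log-concave* if its entries are positive and the ratios $x_{i+1}/x_i$ are strictly decreasing. The main result of this section says that the cones spanned by the columns of the weight matrices cover all such vectors.

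PROPOSITION 8. *For every strictly log-concave $\mathbf{x}\in\mathbb{R}^{m+1}$ there is an admissible pair such that $W=W(\mathbf{a},\mathbf{b})$ has nonzero determinant and $W^{-1}\mathbf{x}$ has positive entries.*

*Proof.* We first treat a limit of the weight matrices. For real numbers $\tau_1>\cdots>\tau_m>0$, let $A(\tau)$ be the square matrix of size $m+1$ whose last column consists of ones, whose first row is $(1,0,\ldots,0,1)$, whose last row is $(0,\ldots,0,1)$, and whose remaining entries are

$$A(\tau)_{ij}=\min(1,\tau_i/\tau_j),\qquad 2\leqslant i\leqslant m,\quad 1\leqslant j\leqslant m.$$

Expand the determinant along the last row and then along the first. In the remaining block, subtract from each row the one below it. The result is triangular, and

$$\det A(\tau)=\prod_{i=2}^{m-1}\Big(1-\frac{\tau_{i+1}}{\tau_i}\Big)\neq0.$$

Put $\sigma(\tau)=(1,\tau_1,\tau_1\tau_2,\ldots,\tau_1\cdots\tau_m)$ and $B(\tau)=\operatorname{diag}(\sigma(\tau))\,A(\tau)$. The matrix $B(\tau)$ is invertible, depends continuously on $\tau$, and has last column $\sigma(\tau)$.

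Let $\mu$ be the sequence of consecutive ratios of $\mathbf{x}$, and let $\mathbf{1}=(1,\ldots,1)$. For small $\delta>0$, the vector

$$\mathbf{y}=\mathbf{x}-\delta B(\mu)\mathbf{1}$$

is strictly log-concave. If $\tau$ is its sequence of consecutive ratios, then $\mathbf{y}=y_1\sigma(\tau)$, and hence

$$B(\tau)^{-1}\mathbf{x}=(0,\ldots,0,y_1)+\delta\,B(\tau)^{-1}B(\mu)\mathbf{1}.$$

As $\delta\to0$ we have $\tau\to\mu$, so $B(\tau)^{-1}B(\mu)\mathbf{1}\to\mathbf{1}$. We may therefore fix $\tau$ such that $B(\tau)^{-1}\mathbf{x}$ has positive entries.

By the prime number theorem, for any $\eta>0$ and all large $T$ the interval $[T,(1+\eta)T]$ contains at least $2m$ primes. Hence there is a sequence of admissible pairs along which $a_1\to\infty$ and $\lambda_j\to\tau_j$ for all $j$. Rescale the columns of the corresponding weight matrices by setting

$$W'=\frac1{s_1}\,W\operatorname{diag}\Big(\frac{a_1}{a_1},\frac{a_2}{a_1},\ldots,\frac{a_m}{a_1},1\Big).$$

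We claim that $W'\to B(\tau)$. The last column of $W'$ has entries $s_i/s_1$, so it equals $\sigma(\lambda)$. For $j\leqslant m$, the $(i,j)$ entry of $W'$ is $s_i/s_1$ times

$$c_{ij}=\frac{a_j\,\nu_i(u_j)}{a_1s_i}.$$

For $2\leqslant i\leqslant m$, formula (2.1) gives $c_{ij}=\min(1,\lambda_i/\lambda_j)$. In the first and last rows we have $c_{11}=1$ and

$$c_{1j}=\frac1{a_1\,(a_1\cdots a_{j-1})}\quad(j\geqslant2),\qquad c_{m+1,j}=\frac1{a_1\lambda_j\,b_{j+1}\cdots b_m},$$

and these two expressions tend to zero. This proves the claim.

Far enough along the sequence, $W'$ is invertible and $W'^{-1}\mathbf{x}$ has positive entries. The same is then true of $W$. $\qquad\square$

## 3. Extensions of De Jonquières type

The maps in this section have integer coefficients. Degrees and multidegrees do not change under field extension, so we assume that $K$ is algebraically closed.

Our first family modifies the monomial chain $y_{i+1}=x_{i+1}x_i^{d-1}$ of [Joh11, Example 2]. We replace $x_i$ by the sum

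$$S_i=x_1+\cdots+x_i,$$

and then add one more coordinate.

PROPOSITION 9. *Let $d\geqslant2$ and $2\leqslant r\leqslant n-1$, and let $m_1,\ldots,m_r$ be integers between $1$ and $d$. Define $F:\mathbb{A}^n\to\mathbb{A}^n$ by*

$$\begin{aligned}
y_1&=x_1,\\
y_{i+1}&=x_{i+1}\,S_i^{\,d-1}&&(1\leqslant i<r),\\
y_{r+1}&=x_{r+1}+x_1^{m_1}+\cdots+x_r^{m_r},\\
y_j&=x_j&&(r+1<j\leqslant n).
\end{aligned}$$

*Then $F$ is a Cremona transformation of degree $d$, and*

$$\deg F^{-1}=m_1+(d-1)\sum_{i=2}^r m_i\,d^{\,i-2}.$$

*Proof.* The equations can be solved successively for $x_1,\ldots,x_n$, so $F$ is birational. Its components are polynomials of degree at most $d$, and $y_2$ has degree exactly $d$. Hence $\deg F=d$.

Take a general line in the target, with affine parameter $t$, so that the $y_i$ are general polynomials of degree one in $t$. The line misses the indeterminacy locus of $F^{-1}$. Therefore $\deg F^{-1}$ is the degree of the pull-back of $\mathcal{O}(1)$ under

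$$\mathbb{P}^1\longrightarrow\mathbb{P}^n,\qquad t\longmapsto(1:x_1(t):\cdots:x_n(t)).$$

This is the degree of the smallest divisor that dominates the polar divisors $D_1,\ldots,D_n$ of the functions $x_1(t),\ldots,x_n(t)$.

We show by induction on $i\leqslant r$ that

(1) $D_1,\ldots,D_i$ have pairwise disjoint supports, and

(2) $\deg(D_1+\cdots+D_i)=d^{\,i-1}$.

Both hold for $i=1$, because $D_1$ is the point $\infty$. Suppose they hold for some $i<r$. By (1), the polar divisor of $S_i$ is $D_1+\cdots+D_i$. Its divisor of zeros $Z_i$ thus has degree $d^{\,i-1}$ and is disjoint from $D_1,\ldots,D_i$. Consider

$$x_{i+1}=y_{i+1}/S_i^{\,d-1}.$$

Both $y_{i+1}$ and $S_i$ have a simple pole at $\infty$, and $d\geqslant2$, so $x_{i+1}$ is regular there. The divisor $Z_i$ depends only on $y_1,\ldots,y_i$, so the general function $y_{i+1}$ vanishes at none of its points. It follows that

$$D_{i+1}=(d-1)Z_i,\qquad\deg D_{i+1}=(d-1)\,d^{\,i-1},$$

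which completes the induction.

Now consider $x_{r+1}=y_{r+1}-x_1^{m_1}-\cdots-x_r^{m_r}$. At a point of $D_i$ with $2\leqslant i\leqslant r$, the only term with a pole is $x_i^{m_i}$. At $\infty$, the only terms with poles are $y_{r+1}$ and $x_1^{m_1}=y_1^{m_1}$, and their difference has a pole of order $m_1$ because the line is general. Hence

$$D_{r+1}=m_1D_1+\cdots+m_rD_r.$$

This divisor dominates $D_1,\ldots,D_r$, and also $D_j=D_1$ for $j>r+1$. Its degree is the asserted one. $\qquad\square$

*Example* 10. The cubic transformation of $\mathbb{P}^4$ given by

$$\big(x_1,\ \ x_2x_1^2,\ \ x_3(x_1+x_2)^2,\ \ x_4+x_1^2+x_2^3+x_3\big)$$

has an inverse of degree $2+2\,(3+1\cdot3)=14$. According to [Joh11, Table 2], no monomial cubic transformation of $\mathbb{P}^4$ has this inverse degree.

Our second family controls the whole multidegree.

PROPOSITION 11. *Let $n=m+2\geqslant4$, and let $W$ be the weight matrix of an admissible pair. There is a constant $C'$ with the following property. If $W$ represents $(d_1,\ldots,d_{n-1})$ and every $d_i$ exceeds $C'$, then some tame automorphism of $\mathbb{A}^n$ with integer coefficients defines a Cremona transformation of multidegree $(1,d_1,\ldots,d_{n-1},1)$.*

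The proof uses two lemmas. For a polynomial map $P$, let $\langle P\rangle$ denote the vector space spanned by $1$ and the components of $P$.

LEMMA 12. *Let $P$ and $Q$ be automorphisms of $\mathbb{A}^N$, let $h\in K[\mathbf{u}]$ be a polynomial on $\mathbb{A}^N$, and define an automorphism $F$ of $\mathbb{A}^{N+1}$ by*

$$F\big(P(\mathbf{u}),z\big)=\big(Q(\mathbf{u}),\,z+h(\mathbf{u})\big).$$

*Then, for $1\leqslant i\leqslant N$,*

$$d_i(F)=\dim_K K[\mathbf{u}]\big/\big(f_1,\ldots,f_{N-i},\ g_1,\ldots,g_{i-1},\ h+f+g\big),$$

*where $f,f_1,\ldots,f_{N-i}\in\langle P\rangle$ and $g,g_1,\ldots,g_{i-1}\in\langle Q\rangle$ are general.*

*Proof.* The graph of $F$ in $\mathbb{P}^{N+1}\times\mathbb{P}^{N+1}$ has a dense open subset isomorphic to $\mathbb{A}^{N+1}$, with coordinates $(\mathbf{u},z)$. Intersect the graph with $N+1-i$ general hyperplanes from the source and $i$ general hyperplanes from the target. The intersection is finite and misses the complement of this open subset. The open subset is smooth, so $d_i(F)$ is the length of the intersection.

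After row reduction, the equations from the source are $z-f,f_1,\ldots,f_{N-i}$, and those from the target are $z+h+g,g_1,\ldots,g_{i-1}$. Eliminating $z$ gives the formula. $\qquad\square$

The second lemma is the standard weighted form of Bézout's theorem.

LEMMA 13. *Give $N$ variables $\mathbf{u}$ positive integer weights $w_1,\ldots,w_N$. Let $\phi_1,\ldots,\phi_N$ be polynomials of positive weighted degrees $e_1,\ldots,e_N$ whose leading forms have no common zero except the origin. Then*

$$\dim_K K[\mathbf{u}]/(\phi_1,\ldots,\phi_N)=\frac{e_1\cdots e_N}{w_1\cdots w_N}.$$

*Proof.* The leading forms are a regular sequence, so they generate the ideal of leading forms of $(\phi_1,\ldots,\phi_N)$. The quotient by this ideal has Hilbert series $\prod_j(1-t^{e_j})/\prod_j(1-t^{w_j})$. Let $t\to1$. $\qquad\square$

*Proof of Proposition 11.* Let $N=m+1$. In the variables $\mathbf{u}=(u_1,\ldots,u_m,v)$, define

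$$\begin{aligned}
P&=\big(u_m,\ \ u_{m-1}+u_m^{a_m},\ \ldots,\ u_2+u_3^{a_3},\ \ (u_1+v)+u_2^{a_2},\ \ v+(u_1+v)^{a_1}\big),\\
Q&=\big(u_1,\ \ u_2+u_1^{b_1},\ \ldots,\ u_m+u_{m-1}^{b_{m-1}},\ \ v+u_m^{b_m}\big).
\end{aligned}$$

The map $Q$ is triangular, and $P$ is triangular in the linear coordinates $u_m,\ldots,u_2,u_1+v,v$. Both are therefore tame automorphisms over $\mathbb{Z}$. Let $C'$ be the largest weighted degree of a component of $P$ or $Q$ with respect to any row of $W$.

Choose $\gamma_1,\ldots,\gamma_N$ as in Definition 5, and put $h=\sum_i\mathbf{u}^{\gamma_i}$. The map $F$ of Lemma 12 is then a tame automorphism over $\mathbb{Z}$. Since $d_i>C'$, for all $f\in\langle P\rangle$ and $g\in\langle Q\rangle$,

$$h+f+g\ \text{ has $\nu_i$-degree $d_i$ and leading form }\ \mathbf{u}^{\gamma_i}.\tag{3.1}$$

We use Lemma 12 to show that $d_i(F)=d_i$ for $1\leqslant i\leqslant N$.

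(1) *The case $i=1$.* The equations $f_1,\ldots,f_m$ define a general line in the coordinates given by $P$. Its coordinate ring is $K[t]$, and each component of $P$ restricts to a polynomial of degree one in $t$. Solving successively, we find that

$$u_m,\quad u_{m-1},\quad\ldots,\quad u_2,\quad u_1+v,\quad v$$

restrict to polynomials of degrees

$$1,\quad a_m,\quad\ldots,\quad a_3\cdots a_m,\quad a_2\cdots a_m,\quad a_1\cdots a_m.$$

Since $v$ has larger degree than $u_1+v$, the degree of $u_1$ equals that of $v$. Thus the degree in $t$ of each variable is its weight under $\nu_1$. By (3.1), the restriction of $h+f+g$ has degree $d_1$, so $d_1(F)=d_1$.

(2) *The case $i=m+1$.* The equations $g_1,\ldots,g_m$ define a general line in the coordinates given by $Q$. On it, $u_j$ has degree $b_1\cdots b_{j-1}$ and $v$ has degree $b_1\cdots b_m$. These are the weights $\nu_{m+1}$, and (3.1) gives $d_{m+1}(F)=d_{m+1}$.

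(3) *The case $2\leqslant i\leqslant m$.* We use the weights $\nu_i$, and write $p=p_i$ and $q=q_i$. By (2.1) and admissibility:

- $u_j^{a_j}$ has degree $p$ if $j\geqslant i$, and degree less than $p$ if $j<i$;
- $u_j^{b_j}$ has degree $q$ if $j\leqslant i$, and degree less than $q$ if $j>i$;
- $v^{a_1}$ has degree $p$, and $v$ has degree $q/(a_1\lambda_i)<q$.

It follows that every variable has weight less than both $p$ and $q$. Moreover, $u_1$ has smaller weight than $v$, so the leading form of $(u_1+v)^{a_1}$ is $v^{a_1}$.

Consequently $f_1,\ldots,f_{m+1-i}$ have degree $p$, and their leading forms are general linear combinations of the $m+2-i$ monomials

$$u_i^{a_i},\ \ldots,\ u_m^{a_m},\ v^{a_1}.$$

Here we use that these monomials come from different components of $P$. The solutions of $m+1-i$ general linear equations in $m+2-i$ unknowns are the multiples of one vector with no zero entry. At a common zero of these leading forms, the coordinates $u_i,\ldots,u_m,v$ are therefore either all zero or all nonzero.

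In the same way, $g_1,\ldots,g_{i-1}$ have degree $q$, and their leading forms are general linear combinations of the $i$ monomials

$$u_1^{b_1},\ \ldots,\ u_i^{b_i}.$$

At a common zero of these, the coordinates $u_1,\ldots,u_i$ are either all zero or all nonzero.

The variable $u_i$ occurs in both lists. Hence a common zero of all these leading forms is either the origin or a point with no zero coordinate. The monomial $\mathbf{u}^{\gamma_i}$ does not vanish at a point of the second kind, so Lemma 13 applies by (3.1). The product of the weights is

$$\prod_{j<i}\frac q{b_j}\cdot\prod_{j\geqslant i}\frac p{a_j}\cdot\frac p{a_1}=\frac{q^{\,i-1}p^{\,m+2-i}}{a_1s_i}=q^{\,i-1}p^{\,m+1-i}.$$

We conclude that

$$d_i(F)=\frac{p^{\,m+1-i}\,q^{\,i-1}\,d_i}{q^{\,i-1}\,p^{\,m+1-i}}=d_i.\qquad\square$$

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Necessity was shown in the introduction. For sufficiency, we may exchange a transformation with its inverse and assume that $d\leqslant e\leqslant d^{\,n-1}$.

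If $e=d$, take

$$(x_1,\ldots,x_n)\longmapsto(x_1,\ x_2+x_1^d,\ x_3,\ldots,x_n).$$

If $e>d$, then $d\geqslant2$, and there is an $r$ with $2\leqslant r\leqslant n-1$ and $d^{\,r-1}\leqslant e\leqslant d^{\,r}$. Choose $m_1,\ldots,m_r$ by Lemma 4. The transformation of Proposition 9 is defined over $K$, has degree $d$, and has an inverse of degree $e$. $\qquad\square$

*Remark* 14. When $d\leqslant e$, the proof produces a birational morphism $\mathbb{A}^n\to\mathbb{A}^n$ with integer coefficients, and the same formula works over every field.

*Proof of Theorem 2.* Let $\Sigma\subseteq\mathbb{R}^{n-1}$ be the set of positive real vectors that satisfy (i) and (ii) and have largest entry $1$. It is compact, and its elements are strictly log-concave.

By Proposition 8 with $m=n-2$, every point of $\Sigma$ has a neighborhood $U$, a weight matrix $W$ with nonzero determinant, and a constant $c>0$ such that all entries of $W^{-1}\mathbf{y}$ are at least $c$ for $\mathbf{y}\in U$. Finitely many of these neighborhoods cover $\Sigma$.

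Let $\mathbf{d}$ be an integer vector satisfying (i) and (ii), and put $t=\max_id_i$. Then $\mathbf{d}/t$ lies in one of these finitely many neighborhoods. For the corresponding $W$ and $c$, the entries of $W^{-1}\mathbf{d}$ are at least $ct$, and the entries of $\mathbf{d}$ are at least $\varepsilon t$. The rows of $W$ are primitive. So, once $t$ exceeds a bound depending only on $n$ and $\varepsilon$, Lemma 6 shows that $W$ represents $\mathbf{d}$, and Proposition 11 gives the required automorphism. Only finitely many $\mathbf{d}$ have $t$ below this bound. $\qquad\square$

*Proof of Corollary 3.* For $n\leqslant3$, every sequence in question is a multidegree by Theorem 1. Let $n\geqslant4$, and put

$$\Omega=\big\{\mathbf{x}\in[0,1]^{n-1}\ \big|\ x_i^2\geqslant x_{i-1}x_{i+1}\ \text{ for }1<i<n-1\big\}.$$

Let $\Omega_\varepsilon\subseteq\Omega$ be the set of positive vectors in $\Omega$ that satisfy (i) and (ii). These sets are bounded and semialgebraic, hence Jordan measurable. As $\varepsilon\to0$, the sets $\Omega_\varepsilon$ increase to the set of strictly log-concave vectors in $\Omega$, so

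$$\operatorname{vol}\Omega_\varepsilon\longrightarrow\operatorname{vol}\Omega>0.$$

The number of sequences in question is at most the number of lattice points in $R\,\Omega$, which is $(\operatorname{vol}\Omega+o(1))R^{n-1}$. By Theorem 2, at least $(\operatorname{vol}\Omega_\varepsilon-o(1))R^{n-1}$ of them are multidegrees. Let $R\to\infty$, and then let $\varepsilon\to0$. $\qquad\square$

## 5. Further discussion

Theorem 1 is a complete answer for the pair $(d_1,d_{n-1})$. The problem for the full multidegree remains open. The example $(1,2,3,4,2,1)$ shows that Corollary 3 cannot hold with "all" in place of "almost all", and Theorem 2 says nothing about sequences whose entries have different orders of magnitude. We expect that the latter restriction can be removed.

CONJECTURE 15. *Fix $n$ and $\varepsilon>0$. All but finitely many sequences of positive integers $(d_0,\ldots,d_n)$ with*

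$$d_0=d_n=1\qquad\text{and}\qquad d_i^2\geqslant(1+\varepsilon)\,d_{i-1}d_{i+1}\quad(0<i<n)$$

*are multidegrees of Cremona transformations of $\mathbb{P}^n$.*

Theorem 1 proves this for $n\leqslant3$, and Theorem 2 proves it for sequences in which $d_1,\ldots,d_{n-1}$ have bounded ratios. Our argument does not reach the general case, because the constants in Lemma 6 and Proposition 11 depend on the weight matrix, and compactness is needed to reduce to finitely many matrices.

The transformations of Theorem 2 are automorphisms of affine space, while those of Proposition 9 contract hypersurfaces of $\mathbb{A}^n$. Such contractions create the groups of poles that carry the digits. We do not know which pairs $(d,e)$ occur as the degrees of an automorphism of $\mathbb{A}^n$ and its inverse when $n\geqslant3$.

## References

[Cre71] L. Cremona, *Sulle trasformazioni razionali nello spazio*, Ann. Mat. Pura Appl. (2) **5** (1871), 131–162.

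[DL14] O. Debarre and B. Lass, *Monomial transformations of the projective space*, arXiv:1401.2631.

[Dol11] I. Dolgachev, *Lectures on Cremona transformations*, lecture notes, Ann Arbor–Rome, 2011.

[Dol12] I. Dolgachev, *Classical algebraic geometry: a modern view*, Cambridge University Press, 2012.

[GM26] G. Grassi and A. Massarenti, *Quadratic Cremona transformations of $\mathbb{P}^4$*, arXiv:2608.18646.

[Hud27] H. Hudson, *Cremona transformations in plane and space*, Cambridge University Press, 1927.

[Huh12] J. Huh, *Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs*, J. Amer. Math. Soc. **25** (2012), 907–927.

[Huh26] J. Huh, *Volume polynomials*, arXiv:2601.13249.

[Joh11] P. M. Johnson, *Inverses of monomial Cremona transformations*, arXiv:1105.1188.

[Laz04] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[Pan00] I. Pan, *Sur le multidegré des transformations de Cremona*, C. R. Acad. Sci. Paris Sér. I **330** (2000), 297–300.

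[Pan01] I. Pan, *Les transformations de Cremona stellaires*, Proc. Amer. Math. Soc. **129** (2001), 1257–1262.

[Pan13] I. Pan, *On Cremona transformations of $\mathbb{P}^3$ with all possible bidegrees*, arXiv:1304.2038.

[PS14] I. Pan and A. Simis, *Cremona maps of de Jonquières type*, arXiv:1403.1197.

[PR14] L. Pirio and F. Russo, *Quadro-quadric Cremona transformations in low dimensions via the JC-correspondence*, Ann. Inst. Fourier **64** (2014), 71–111.

[She60] G. C. Shephard, *Inequalities between mixed volumes of convex sets*, Mathematika **7** (1960), 125–138.
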